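\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\qed}{\hfill\ensuremath{\square}\medskip}
\newcommand{\pf}{\noindent\textbf{Proof}. }
\newcommand{\R}{\mathbf{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\title{Surface bound states on slanted slits: large nodal sets and failure of null controllability for the Dirichlet Laplacian in a three-dimensional Lipschitz domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
This paper concerns two estimates for the Dirichlet Laplacian that are known in $C^1$ domains: Yau's upper bound $C\sqrt\lambda$ for the area of nodal sets, and the observability inequality for the heat equation. We show that both fail in Lipschitz domains in $\R^3$. For every $\gamma>0$ we construct a bounded Lipschitz domain with a sequence of Dirichlet eigenfunctions whose nodal sets have area at least $\lambda^\gamma$, and which are smaller than $\exp(-\lambda^\gamma)$ on compact subsets. The heat equation in this domain is not null controllable in any time, even if the control acts everywhere outside a thin neighborhood of one circle. The boundary carries periodic arrays of slanted slits. By reducing each slit to one scalar condition on its aperture, we obtain surface bound states whose frequency can be tripled repeatedly with bounded slopes. These states suppress the tail of a whispering gallery wave.
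\end{abstract}

\section{Introduction}
We study the eigenfunctions
$$-\Delta\varphi=\lambda\varphi\quad\mbox{in }\Omega,\qquad \varphi=0\quad\mbox{on }\partial\Omega,\qquad\|\varphi\|_{L^2(\Omega)}=1,$$
of a bounded Lipschitz domain $\Omega\subset\R^3$. Throughout, Lipschitz means that $\Omega$ is locally the region above the graph of a Lipschitz function. Two questions are considered.
\begin{itemize}
\item[(Q1)] Does the upper bound in Yau's conjecture, $\mathcal H^2(\{\varphi=0\}\cap\Omega)\le C_\Omega\sqrt\lambda$, hold?
\item[(Q2)] Is the Dirichlet heat equation null controllable from every nonempty open set $\omega\subset\Omega$? By duality, null controllability in time $T$ means that
\begin{equation}\label{obs}
\|e^{T\Delta}f\|^2_{L^2(\Omega)}\le C\int_0^T\|e^{t\Delta}f\|^2_{L^2(\omega)}\,dt\quad\mbox{for all }f\in L^2(\Omega).
\end{equation}
\end{itemize}
The answer to (Q1) is affirmative for analytic boundaries \cite{DF}, for $C^1$ domains and domains with a small local Lipschitz constant \cite{LMNN}, and for quasiconvex Lipschitz domains \cite{ZZ}. The answer to (Q2) is affirmative for smooth domains \cite{FI,LR} and for locally star-shaped Lipschitz domains \cite{AEWZ}; see also \cite{BP,BM}. The general Lipschitz case is recorded as open in \cite{GLMO}. In the opposite direction, obstacles with no regularity can trap waves arbitrarily well \cite{CS}. We answer both questions in the negative.

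\begin{thm}\label{main}
For every $\gamma>0$ there are a bounded Lipschitz domain $\Omega\subset\R^3$, a circle $\mathcal C\subset\partial\Omega$, and Dirichlet eigenfunctions $\varphi_j$ with eigenvalues $\lambda_j\to\infty$, such that:
\begin{itemize}
\item[(i)] $\mathcal H^2(\{\varphi_j=0\}\cap\Omega)\ge\lambda_j^\gamma$ for all $j$.
\item[(ii)] On each compact subset of $\Omega$, $|\varphi_j|\le\exp(-\lambda_j^\gamma)$ for large $j$.
\item[(iii)] The inequality \eqref{obs} fails for every $T>0$ and every $\omega$ with $\overline\omega\cap\mathcal C=\emptyset$.
\end{itemize}
\end{thm}

By (ii), the Lebeau--Robbiano spectral inequality fails already for single eigenfunctions. The Lipschitz character of $\Omega$ depends on $\gamma$.

The starting point is the analysis of Lin and Zhang \cite{LZ} for a conducting slab with a periodic array of slits. They reduce the problem to the slit apertures, where the one propagating mode of a slit contributes a rank-one term that is tuned by the length of the slit. This term produces surface bound states. A Dirichlet graph supports no such states with a real wave vector. It does support them if the field also decays along the surface in a direction oblique to the slits, and these are the states used here.

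Several other ideas are borrowed. Passing to ever higher frequencies in order to obtain fast decay goes back to Pli\'s \cite{Plis} and Miller \cite{Miller}, who varied the coefficients of the equation. Long branches are used as tuning devices in \cite{CNP}, and small deformations of a wall are used to cancel radiation in \cite{Naz}. The passage from quasimodes to eigenfunctions follows an idea of Hassell \cite{Has}.

Section 2 constructs the surface bound states in two dimensions. In Section 3 they are placed on one face of a circular wedge and combined with a whispering gallery wave. Section 4 removes the remaining error by a small change of the boundary. Theorem \ref{main} is proved in Section 5, and Section 6 contains closing remarks.

\section{Aperture equations and surface bound states}
\subsection{Modes and the reduction to the slit apertures}
In the $(\xi,Y)$ plane let
$$\cL=\Delta+\sqrt3\,p\,\partial_\xi+p^2+\mu^2,\qquad a=(p^2/4+\mu^2)^{1/2},$$
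where either $p>0$ and $\mu\ge0$, or $(p,\mu)=(0,3/2)$. The equation $\cL v=0$ says that $w=e^{\sqrt3p\xi/2}v$ solves $\Delta w+a^2w=0$.

A \emph{profile} is a smooth regular $\pi$-periodic curve $\Gamma$ along which $\xi$ is nondecreasing. A \emph{mode} consists of $\Gamma,p,\mu$ and a real function $v\ne0$ such that $\cL v=0$ above $\Gamma$, $v=0$ on $\Gamma$, $v(\xi+\pi,Y)=-v(\xi,Y)$, and for large $Y$
\begin{equation}\label{ray}
v=\sum_{n\ \rm odd}c_ne^{in\xi-\omega_nY},\qquad\omega_n^2=n^2-i\sqrt3\,pn-p^2-\mu^2 .
\end{equation}
For $p>0$ the numbers $\omega_n^2$ are not real, and we take $\Re\omega_n>0$. For $p=0$ we take the limiting values, which are nonzero. In both cases $\omega_{-n}=\overline{\omega_n}$. The scaling
$$\cS:(\Gamma,p,\mu,v)\mapsto(\Gamma/3,\,3p,\,3\mu,\,v(3\,\cdot))$$
maps modes with $p>0$ to modes. Two modes are \emph{joined} if, up to the sign of $v$, they are the ends of a piecewise smooth path of modes with constant $\mu$.

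\begin{rmk}\label{finite}
The normal derivative of a nonzero Helmholtz solution that vanishes on a smooth planar curve has no zero of infinite order on the curve. Otherwise the equation would force all derivatives to vanish at that point. After conformal flattening and odd reflection, this contradicts strong unique continuation for $|\Delta w|\le C|w|$.
\end{rmk}

Fix a vertical half-strip $\Pi$ of width $4\pi/3$, closed at the bottom by a smooth convex cap. For $\Delta+1$ its first transverse mode propagates with wavenumber $\zeta_1=\sqrt7/4$. The others are evanescent with rates $\zeta_l=(9l^2/16-1)^{1/2}$, $l\ge2$. There is no decaying Dirichlet solution in $\Pi$, since the multiplier $\partial_Yw$ gives $\partial_\nu w=0$ on the cap. Hence, by the Fredholm theory for cylindrical ends \cite{NP}, every compactly supported source has a bounded solution, and the bounded homogeneous solutions form a line. We choose the origin of height so that their first transverse coefficient is a multiple of $\sin\zeta_1Y$.

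A \emph{slit of depth $L$} is a copy of $\Pi\cap\{Y<L\}$ scaled by $1/a$. Let $w_l,w_l'$ be the transverse coefficients of $w$ and $a^{-1}\partial_Yw$ on its aperture. Subtract from a solution in the slit its growing evanescent components, cut off near the cap. What remains extends to a bounded solution in $\Pi$ with a source of relative size $O(e^{-cL})$. Therefore the slit is equivalent to the aperture conditions
\begin{align}
&w_l'=\zeta_lw_l\quad(l\ge2),\label{ap1}\\
&\zeta_1w_1\cos\zeta_1L-w_1'\sin\zeta_1L=0,\label{ap2}
\end{align}
perturbed by a linear operator of norm $O(e^{-cL})$. The scalar condition \eqref{ap2} is the counterpart of the rank-one term in \cite{LZ}.

Remove $M$ slits per period from the region above a profile, and call the rest the \emph{head}. An \emph{open mode with $M$ slits} is a nonzero real antiperiodic solution in the head which vanishes on the walls and satisfies \eqref{ray} and \eqref{ap1}. No condition is imposed on the vectors $\mathbf c=(\zeta_1w_1,w_1')\in\R^2$. A depth is \emph{admissible} for a slit if \eqref{ap2} holds. The admissible depths form one residue class modulo $\pi/\zeta_1$ if $\mathbf c\ne0$, and every depth is admissible if $\mathbf c=0$.

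We use the weak formulation on one truncated period, with the Dirichlet-to-Neumann map of \eqref{ray} at the top and with the $M$ numbers $w_1'$ as additional unknowns. The form is coercive up to a compact term. Thus the open modes are the nonzero elements of the kernel of a real Fredholm operator of index $M$.

\begin{lem}\label{corr}
Consider a compact family of modes, or of open modes together with admissible depths modulo $2\pi/\zeta_1$. Perturb the equations by a small change of the profile and of $p,\mu$, and by attaching sufficiently deep slits. Then every path of approximate solutions close enough to the family can be corrected to a path of exact solutions, by changing $v$ and displacing non-vertical arcs of $\Gamma$ vertically. The correction is bounded by a constant times the residual and depends smoothly on the data.
\end{lem}
\pf For open modes we include \eqref{ap2} among the equations. Pull the problem back to a fixed domain. In the linearized problem a vertical displacement $\eta$ acts as the Dirichlet datum $-\eta\,\partial_Yv$. The range of the linearization is closed and has finite codimension. An annihilator consists of a solution $v^*$ of the adjoint equation with $v^*=0$ on $\Gamma$, together with multipliers for \eqref{ap2}. Varying $\eta$ gives $\partial_\nu v\,\partial_\nu v^*=0$ on a non-vertical arc. By Remark \ref{finite}, $v^*=0$. The multipliers then vanish as well, because the functionals in \eqref{ap2} are independent.

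The linearization is therefore onto, and locally a finite-dimensional space of smooth $\eta$ suffices. Local right inverses can be patched by a partition of unity, and they are uniformly bounded by compactness. The contraction principle gives the assertion. \qed

In particular, two exact solutions with the same depths and the same $\mu$, both close to one member of the family, are joined: one corrects the segment between them.

\subsection{Deformation of the modes and tripling of the frequency}
\begin{lem}\label{one}
Any two open modes with one slit and the same $\mu$ are connected, up to sign, by a piecewise analytic path of such open modes. Along the path $p$ is monotone, and there is a continuous admissible depth with any prescribed admissible initial value.
\end{lem}
\pf First connect the two heads. Make $\xi$ strictly increasing on the arc between consecutive slits by a small affine deformation of its parametrization. Then interpolate between the two parametrizations and between the two values of $p$, so that the slit has width $4\pi/(3a)$ at all times. After local pull-backs we have a piecewise analytic family of Fredholm operators of index one.

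Near each parameter value $t_0$, the Lyapunov--Schmidt reduction gives an analytic matrix with one more column than rows. It has a nontrivial analytic null vector, which is nonzero at $t_0$ after division by a power of $t-t_0$. Finitely many such branches cover the path. At their junctions, and at the two ends, we have two nonzero elements of one kernel. After a change of sign, the segment between them avoids zero.

On each analytic piece, either $\mathbf c\equiv0$ or the line spanned by $\mathbf c$ extends analytically across its zeros. Hence each piece carries an analytic admissible depth. If two depths at a junction do not agree modulo $\pi/\zeta_1$, then $\mathbf c=0$ there. In that case we keep the mode fixed while moving the depth. \qed

An \emph{$\epsilon$-closing} of an open mode $v$ is a mode whose slits have depths that are admissible for $v$ and exceed $1/\epsilon$, and whose head, parameters and field in the head are within $\epsilon$ of those of $v$. By Lemma \ref{corr}, such closings exist for every $\epsilon>0$.

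\begin{lem}\label{three}
Let $v$ be an open mode with one slit and $p>0$. There is $\epsilon>0$ with the following property. Let $\mathbf m$ be an $\epsilon$-closing of $v$ with parameter $\mu$, and let $u$ be an open mode with one slit and parameter $3\mu$. Then, for $\epsilon'$ small depending on $\mathbf m$ and $u$, the mode $\cS\mathbf m$ is joined to every $\epsilon'$-closing of $u$ with parameter $3\mu$.
\end{lem}
\pf The open mode $\cS v$ has three slits, so the solution space on its head has dimension at least three. Since $\mathbf c$ has two components, this space contains some $v'\ne0$ with $\mathbf c=0$ in the first slit.

Start from the depths $(L,L,L)$ of $\cS\mathbf m$ and follow a segment from $\cS v$ to $\pm v'$ that avoids zero. As in Lemma \ref{one}, admissible depths can be carried along, and they change by a bounded amount. At $v'$ increase the first depth by $n\pi/\zeta_1$, and return along the same segment. If $\epsilon$ is small, Lemma \ref{corr} applies to this path uniformly in $n\ge0$. It joins $\cS\mathbf m$ to modes $\mathbf m_n$ with depths $(L+n\pi/\zeta_1,L,L)$.

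Now regard the second and third slits as part of the head. As $n\to\infty$ the aperture equations converge, and so do the corrections. Hence $\mathbf m_n$ is an $o(1)$-closing of a fixed open mode $u'$ with one slit. Connect $u'$ to $u$ by Lemma \ref{one}, with admissible depth $L(t)$ and $L(0)=L$. For large $n$, close this path at depth $L(t)+n\pi/\zeta_1$ by Lemma \ref{corr}. Every large admissible depth of $u$ is reached in this way, after a last change of depth if $\mathbf c=0$ for $u$. \qed

\begin{prop}\label{family}
There is a smooth family of modes $(\{Y=h_t(\xi)\},p_t,3/2,v_t)$, $t\in\R$, whose profiles are smooth graphs, with the following properties.
\begin{itemize}
\item[(i)] For $t\le0$ we have $p_t=p_*3^t$, and the mode is a smooth function of $p\in[0,p_*]$.
\item[(ii)] For $j\le t\le j+1$, $j=0,1,\dots$, the mode is $\cS^j\mathbf g_j(t-j)$. The paths $\mathbf g_j$ lie in a compact family of modes with $p>0$, and their derivatives are bounded uniformly in $j$.
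\item[(iii)] The family is constant near each positive integer, on intervals of a fixed length.
\end{itemize}
\end{prop}
\pf Take an open mode $v$ with one slit and $\mu=0$, and let $\epsilon$ be given by Lemma \ref{three}. Apply that lemma with $u=v$ and a fixed $\mathbf m$. It shows that all sufficiently fine closings of $v$ with $\mu=0$ are joined to each other. Let $\mathbf m'$ be one of them which is also an $\epsilon/2$-closing. A second application gives a path $\mathbf g_\infty$ from $\mathbf m'$ to $\cS\mathbf m'$.

Put $\mu_j=\frac32\,3^{-j}$. For $j\ge j_0$, Lemma \ref{corr} corrects $\mathbf m'$ to an $\epsilon$-closing $\mathbf m^{(j)}$ of $v$ with parameter $\mu_j$. It also corrects $\mathbf g_\infty$ to a path $\mathbf g_j$ from $\mathbf m^{(j)}$ to $\cS\mathbf m^{(j+1)}$, and $\mathbf g_j\to\mathbf g_\infty$.

For $j=j_0-1,\dots,0$ choose an open mode $u_j$ with one slit and parameter $\mu_j$, with $p>0$ for $j\geq1$ and $p=0$ for $j=0$. The last choice is possible because the slit then has width $8\pi/9<\pi$. Let $\mathbf m^{(j)}$ be a closing of $u_j$ with the same parameters. Take it so fine that it is joined to $\cS\mathbf m^{(j+1)}$ and, for $j\ge1$, that Lemma \ref{three} applies to it with $v=u_j$. This defines the remaining paths $\mathbf g_j$.

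Next we remove the vertical tangents. Parametrize each profile with constant speed by $(\xi(s),Y(s))$, where $\xi(s)-s$ is $\pi$-periodic with mean zero. Replace $\xi$ by $(1-\epsilon_0)\xi+\epsilon_0s$ for one small $\epsilon_0$. This operation commutes with $\cS$. Restore the equations by Lemma \ref{corr}, first at the modes $\mathbf m^{(j)}$ and then along the paths.

Finally, near the last point of $\mathbf g_0$ where $p=0$, Lemma \ref{corr} gives a family which is smooth in $p\in[0,p_*]$. It also joins that family to the rest of $\mathbf g_0$ within $p>0$. It remains to adjust the signs successively and to reparametrize the pieces. \qed

Set $N_t=3^{\max(0,\lfloor t\rfloor)}$. Then $v_t$ contains only odd multiples $n$ of $N_t$, the slopes of $h_t$ are uniformly bounded, and $p_t\asymp3^t$. Moreover, there is $b\in(0,1)$ such that
\begin{equation}\label{decay}
\Re\omega_n\ge3bp_t\quad\mbox{for all }t\mbox{ and all odd multiples }n\mbox{ of }N_t .
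\end{equation}
This follows from compactness, together with $\Re\omega_1\sim\sqrt{3/5}\,p$ as $p\to0$.

\subsection{An overview of the construction in three dimensions}
We place slanted slits on one face of a narrow wedge with a circular edge, and let $t$ increase with the distance from the edge. This gives a surface wave $U$ whose decay rate grows from about $k^{2/3}$ to a large power of the wavenumber $k$. The wave $U$ decreases away from the edge, so it needs a source. The source is a whispering gallery wave $W$ running along the edge. The period is chosen so that the slits diffract $W$ only into evanescent orders. Near the edge $W$ dominates, and $U$ can be cut off there. A little farther out $U$ dominates, and $W$ can be cut off.

\section{Asymptotic expansion of the wave field in a grooved wedge}
\subsection{Geometry and scaling}
Let $(\rho,\theta,x_3)$ be cylindrical coordinates and $X=1-\rho$. For a small angle $\delta$ put
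$$x=X\cos\delta+x_3\sin\delta,\qquad y=X\sin\delta-x_3\cos\delta .$$
The wedge $0<y<x\tan\delta$ has the flat bottom face $x_3=0$ and the top face $y=0$. We have
$$\cP:=\rho^{1/2}(\Delta+k^2)\rho^{-1/2}=\partial_x^2+\partial_y^2+\rho^{-2}(\partial_\theta^2+\tfrac14)+k^2 .$$
For a large integer $m$ and a bounded real parameter $E$, define
\begin{gather*}
\kappa=3m,\quad K=2m,\quad k^2=\kappa^2+E\kappa^{4/3},\quad\xi=m(\theta-\sqrt3\,x),\quad Y=Ky,\\
\ell=\kappa^{-2/3},\quad r_0=\ell(\log\kappa)^{2/3},\quad r_1=\kappa^{-1/2},\quad r_2=\kappa^{-2/5}.
\end{gather*}
Given $\beta,B\ge1$, let
$$t(x)=t_0+\beta\log_3(1+x/r_1),\qquad P(x)=Kp_{t(x)},\qquad \alpha_U(x)=\kappa^{-3B-3}\exp\Big(-\int_0^xP\Big),$$
where $t_0$ is determined by $P(0)r_0=B\log\kappa$. Thus $P\asymp P(0)(1+x/r_1)^\beta$ and $p_t\ge c\kappa^{-1/3}$.

The constants are chosen in the following order: $\beta$; then $M_0$ and $\delta$ in Lemma \ref{carl}; then an accuracy $n$; then $B$ and $C_1$; and finally $m$. \emph{In bounds of the form $\kappa^{\pm C}$, the exponent $C$ never depends on $n$, $B$ or $C_1$.} For $x\le6r_2$ all frequencies $KN_t$ are at most $\kappa^C$.

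\subsection{The surface wave}
\begin{lem}\label{lemU}
For every $n$ there are real functions $H(x,\xi)$ and $U=\alpha_U(x)V(x,\xi,Y)$ on $0\le x\le6r_2$, continuous in $E$, with $H$ being $\pi$-periodic in $\xi$, such that the following hold.
\begin{itemize}
\item[(i)] In $Y\ge H$, $\cP U=O(\kappa^{-n}\alpha_Ue^{-bPy})$ and $U=O(\kappa^C\alpha_Ue^{-bPy})$. The trace of $U$ on $Y=H$ is $O(\kappa^{-n}\alpha_U)$. These bounds hold with three derivatives.
\item[(ii)] For bounded $N_tY$, the functions $N_t(H-h_t)$ and $V-v_t$ are $O(\kappa^{-2/5})$, together with all their derivatives with respect to $N_t\xi$, $N_tY$ and $t$.
\end{itemize}
\end{lem}
\pf Substitution gives $K^{-2}\alpha_U^{-1}\cP U=\cL_tV+RV$, where $\cL_t$ has the parameters $(p_t,3/2)$. We work in the variables $(N_t\xi,N_tY)$, dividing the equation by $N_t^2$. The terms of $R$ have three origins. Derivatives in the slow variable $x$ carry a factor $O(1/(Kr_1))$. The difference $k^2-\kappa^2$ gives $O(\kappa^{-2/3})$. The coefficient $\rho^{-2}$ is expanded to high order in $y=p_tY/P$, which gives a polynomial in $p_tY$ with coefficients $O(r_2)$ and a negligible remainder. Hence all coefficients of $R$ are $O(e)$, where $e=\kappa^{-2/5}$.

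Say that a function has size $\sigma$ if it is $O(\sigma e^{-b'p_tY})$ for some $b'\in(b,2b)$, and if for $t$ below some fixed negative number it has the form
\begin{equation}\label{class}
\Re\big(e^{i\xi-\omega_1Y}Q(p_tY)\big)+O(\sigma e^{-b''Y}),\qquad1<b''<2,
\end{equation}
with a polynomial $Q$ whose coefficients are $O(\sigma)$. The same bounds are required for all derivatives, including those in $t$. Then $v_t$ has size $1$. Since $\partial_t\omega_1=O(p_t)$, the operator $R$ maps size $\sigma$ to size $e\sigma$.

Start from $V=v_t$ and $H=h_t$, with $v_t$ extended smoothly below the profile. Suppose that the interior residual $f$ has size $\sigma\le e$ and that the boundary residual $g$ is $O(\sigma)$. We solve
\begin{equation}\label{cell}
\cL_tw=-f\quad\mbox{in }Y>h_t,\qquad w+\eta\,\partial_Yv_t=-g\quad\mbox{on }Y=h_t .
\end{equation}
Above the profile, a particular solution is found for each Fourier coefficient by an ordinary differential equation, using \eqref{decay}. The problem that remains is solvable by the surjectivity proved in Lemma \ref{corr}.

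All bounds are uniform except for the first term in \eqref{class}. For that term we solve $p^2\tilde Q''-2\omega_1p\tilde Q'=-Q$ with $\tilde Q(0)=0$. The coefficients of $\tilde Q$ are $O(\sigma/p)$, but $\tilde Q(pY)=O(\sigma)$ for bounded $Y$. Thus $w$ has size $\kappa^{1/3}\sigma$, while $w$ and $\eta$ are $O(\sigma)$ near the profile.

Problem \eqref{cell} contains no derivative in $t$, so local solutions can be patched by a partition of unity in $t$. Near a positive integer $t=j$ the data have the shorter antiperiod $\pi/3^j$, and we solve in that class. The corrections then have the shorter period on a smaller neighborhood of $j$, which suffices for finitely many steps.

Extend $w$ smoothly below the profile and replace $(V,H)$ by $(V+w,H+\eta)$. The accumulated corrections near the profile are $O(e)$. By Taylor's formula, moving from $h_t$ to the actual boundary produces errors $O(e\sigma)$. The only other new error is $Rw$, of size $e\kappa^{1/3}\sigma=\kappa^{-1/15}\sigma$. Finitely many steps prove the lemma. \qed

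Let $\sigma(x)\in[0,1]$ be a cutoff that vanishes for $x\le\ell$ and $x\ge3.5r_2$ and equals $1$ on $[2\ell,3r_2]$. The grooved wedge is
$$D=\{0<x<6r_2,\ \ K^{-1}\sigma(x)H(x,\xi)<y<x\tan\delta\}.$$
We denote its top face by $\Sigma$.

\subsection{The whispering gallery wave}
Put $c_*=\frac23\sqrt{2\cos\delta}$ and $\alpha_W(x)=\exp(-c_*(x/\ell)^{3/2})$.

\begin{lem}\label{lemW}
For every $J$ and $C_1$, and all large $m$, there are a value of $E$ in a fixed interval and a complex function $W$ on $D\cap\{x\le2C_1r_0\}$, vanishing on the bottom face, with the following properties.
\begin{itemize}
\item[(i)] With three derivatives, $\cP W$ and $W|_\Sigma$ are $O(\kappa^{-J})$, and $W=O(\kappa^C\alpha_W)$. Also $\|\Re W\|_{L^2(x<\ell)}\ge\kappa^{-C}$.
\item[(ii)] On $\Sigma\cap\{x\le\ell\}$, $\partial_yW=e^{i\kappa\theta}a(x)$ with $|a|\ge c\,(x/\ell)^{\pi/\delta-1}$.
\item[(iii)] On $\Sigma\cap\{x\ge\ell\}$, $\partial_yW=a(x)e^{i\kappa\theta}(F_{\sigma(x)}(\xi)+o(1))$ with $a\ge\alpha_W$. Here $F_\sigma$, $0\le\sigma\le1$, is a fixed smooth family of functions without zeros of infinite order. The error, and the derivatives of $\log a$, are $o(1)$ in every $C^j$ norm in the variables $(\xi,\kappa\theta)$.
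\end{itemize}
\end{lem}
The proof is a boundary layer expansion and is given in the appendix. From now on $E$ has this value.

\subsection{The total field and its envelope}
Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define $\Phi$ by
$$\Phi'=P\,(1+\chi(x/r_0)),\qquad e^{-\Phi}=\alpha_U\quad\mbox{for }x\ge2r_0 .$$
With $r=x+r_0$ and $\tau=b/4$, set
\begin{equation}\label{psi}
\psi=-\Phi-\tau\Phi'y+M_0\Phi'y^2/r,\qquad\alpha=\chi\big(x/(C_1r_0)\big)\alpha_W+\alpha_U .
\end{equation}

\begin{lem}\label{approx}
There is $c_0>0$ such that for every $n$, with suitable $B,C_1$ and all large $m$, there is a real function $u_0$ on $D\cap\{x\le3r_2\}$ which vanishes on both faces and satisfies:
\begin{itemize}
\item[(i)] $(\Delta+k^2)u_0$ and its gradient are bounded by $\kappa^{-n}e^\psi$, and $\|u_0\|_{L^2(x<\ell)}\ge\kappa^{-C}$;
\item[(ii)] within distance $(KN_t)^{-1}$ of $\Sigma$, $e^\psi\le\kappa^C\alpha$ and $|\nabla^ju_0|\le\kappa^C\alpha$ for $j\le3$;
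\item[(iii)] for $0<\vartheta<1$, the subset of $\Sigma$ where $|\partial_yu_0|\le\vartheta\alpha$ has area at most $\kappa^C\vartheta^{c_0}$.
\end{itemize}
\end{lem}
\pf Put
$$\rho^{1/2}u_0=\chi\Big(\frac x{C_1r_0}\Big)\Re W+\Big(1-\chi\Big(\frac{4x}{r_0}\Big)\Big)\chi\Big(\frac{3|y|}{x\tan\delta}\Big)U .$$
We have $e^\psi\ge c\,e^{-\Phi-bPy/2}$. Where the first cutoff of $U$ varies, $x\le r_0/2$, so that $\alpha_U\le\kappa^{-B/2}e^{-\Phi}$. Where the second varies, $Py\ge c\delta B\log\kappa$. Both errors are thus at most $\kappa^{C-c\delta B}e^\psi$, and we choose $B$ large.

For $x\le2C_1r_0$ we have $e^\psi\ge\kappa^{-3B-3-4BC_1}$. Where the cutoff of $W$ varies, $\alpha_W\le\kappa^{-c_*C_1^{3/2}}$. We choose $C_1$ so large that this error is acceptable too, and then take high orders in Lemmas \ref{lemU} and \ref{lemW}. Subtracting an extension of the remaining trace on $\Sigma$ gives (i).

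For $x\le2r_0$ we have $e^{-\Phi}\le\kappa^{-3}\le\alpha_W$, and elsewhere $e^{-\Phi}=\alpha_U$. This gives (ii).

For $x\le\ell$, (iii) follows from Lemma \ref{lemW}(ii). Cover the rest of $\Sigma$ by patches of diameter comparable to $(KN_t)^{-1}$. Where a cutoff in $x$ varies, the wave being cut off is negligible compared with the other one. For $x\le C_1r_0$, the function $\partial_yu_0$ on a patch is therefore a constant of size at least $c\alpha$ times
$$a_1\Re\big(e^{i\kappa\theta}F_\sigma(\xi)\big)+a_2F(\xi)+o(1),\qquad a_1^2+a_2^2=1,$$
where $F$ is the trace of $\partial_Yv$ for the mode with $p=0$. For larger $x$ it is $KN_t\alpha_U$ times the rescaled trace of $\partial_Yv_t$, up to $o(1)$.

These model functions form a compact family, and by Remark \ref{finite} none has a zero of infinite order. Hence at each point some directional derivative of order at most a fixed $j_1$ is bounded below. This property survives the $o(1)$ errors. On an interval where $|f^{(j)}|\ge c$, the set $\{|f|\le\vartheta\}$ has length $O(\vartheta^{1/j})$. Fubini's theorem now gives (iii). \qed

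\section{Correction of the boundary}
\subsection{A Carleman estimate and the linearized problem}
Let $\Sigma'$ be the union of $\Sigma$ and the end face $x=6r_2$. Put $P_\pm=e^{\mp\psi}(\Delta+k^2)e^{\pm\psi}$ and $\mathcal D=H^2(D)\cap H^1_0(D)$. The edges of $D$ are convex and its faces have curvature at most $\kappa^C$. Hence $\mathcal D$ is the domain of the Dirichlet Laplacian, and the integral identity for second derivatives \cite[Chapter 3]{Gri} gives
\begin{equation}\label{H2}
\|z\|_{H^2}\le\kappa^C(\|P_\pm z\|+\|z\|),\qquad z\in\mathcal D .
\end{equation}
Norms without a subscript are $L^2$ norms.

\begin{lem}\label{carl}
There are $M_0$ and $\delta$, depending only on $\beta$ and the family of modes, such that for large $m$
$$\|z\|\le\kappa^C\big(\|P_-z\|+\|\partial_\nu z\|_{L^2(\Sigma')}\big),\qquad z\in\mathcal D .$$
\end{lem}
\pf Write $P_-=\mathcal A+\mathcal B$ with $\mathcal A=\Delta+k^2+|\nabla\psi|^2$ and $\mathcal B=-2\nabla\psi\cdot\nabla-\Delta\psi$. For real $z$, integration by parts gives
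\begin{equation}\label{id}
\begin{split}
\|P_-z\|^2={}&\|\mathcal Az\|^2+\|\mathcal Bz\|^2+4\int_D\psi''(\nabla z,\nabla z)\\
&+\int_D\big(4\psi''(\nabla\psi,\nabla\psi)-\Delta^2\psi\big)z^2-2\int_{\partial D}\partial_\nu\psi\,|\partial_\nu z|^2 .
\end{split}
\end{equation}
We have $|\Phi^{(j+1)}|\le C_j\Phi'r^{-j}$, $|y|\le2\delta r$ and $r\Phi'\ge c\log\kappa$. Let $M_0\delta$ be small compared with $\tau$, and put $q=\Phi'/r$. Then, with constants independent of $M_0$ and $\delta$,
$$-\psi_x\asymp\Phi',\qquad-\psi_y\asymp\tau\Phi',\qquad\psi_{yy}=2M_0q,\qquad|\psi_{xx}|+|\psi_{xy}|\le Cq .$$
The azimuthal direction is an eigenvector of $\psi''$ with eigenvalue $\rho^{-1}\partial_\rho\psi>0$. So for large $M_0$ and every vector $\mathbf v$,
$$\psi''(\mathbf v,\mathbf v)\ge q\,(M_0\mathbf v_y^2-C\mathbf v_x^2).$$
In particular $\psi''(\nabla\psi,\nabla\psi)\ge q\Phi'^2$ if $M_0$ is large. The definition of $\mathcal B$ gives
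$$|z_x|\le C\big(|z_y|+|\mathcal Bz|/\Phi'+M_0|z|/r\big).$$
Insert this into the term $Cqz_x^2$. The first contribution is absorbed by $M_0qz_y^2$, which fixes $M_0$. Since $r\Phi'\to\infty$, the second is absorbed by $\|\mathcal Bz\|^2$. For the same reason the third, and the term $\Delta^2\psi=O(M_0q/r^2)$, are absorbed by $q\Phi'^2z^2$.

On the bottom face, $\partial_\nu\psi=-\psi_x\sin\delta+\psi_y\cos\delta<0$ for small $\delta$, so this face contributes a nonnegative term to \eqref{id}. We obtain
$$\int_Dq\Phi'^2z^2\le C\|P_-z\|^2+C\int_{\Sigma'}\Phi'|\partial_\nu z|^2,$$
which implies the lemma. \qed

\begin{lem}\label{inv}
There is a linear map $f\mapsto(w,g)$ on $L^2(D)$, with $g$ smooth, such that
$$P_+w=f,\qquad w+g\in\mathcal D,\qquad\|w\|_{H^2}+\|g\|_{C^2}\le\kappa^C\|f\| .$$
The function $g$ vanishes near the edges and the bottom face. In $x\le3r_2$ it is supported within distance $(KN_t)^{-1}$ of $\Sigma$, in a set where $|\partial_yu_0|\ge\kappa^{-C}\alpha$.
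\end{lem}
\pf Let $\vartheta$ be a negative power of $\kappa$. Multiply $1-\chi(|\partial_yu_0|/(\vartheta\alpha))$, continued by $1$ for $x>3r_2$, by a cutoff which removes strips of width $\vartheta$ around the edges and around $x=3r_2$. This gives a function $\chi_1$ on $\Sigma'$ with polynomially bounded $C^2$ norm. By Lemma \ref{approx}(iii), $\chi_1=1$ outside a set of area $\kappa^C\vartheta^c$.

Let $\mathcal J$ be a mollifier at scale $\vartheta$ on each face, and let $\mathcal K=\chi_1\mathcal J$. The trace theorem and the embedding $H^{1/2}\subset L^4$ on each face give
$$\|\partial_\nu z-\mathcal K^*\partial_\nu z\|_{L^2(\Sigma')}\le\kappa^C\vartheta^{c}\|z\|_{H^2},$$
with $C,c$ independent of $\vartheta$. Choose $\vartheta$ so small that this term is absorbed in Lemma \ref{carl} by means of \eqref{H2}. Then
$$\|z\|\le\kappa^C(\|P_-z\|+\|\mathcal K^*\partial_\nu z\|),\qquad z\in\mathcal D.$$
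By the Riesz representation theorem there are $w\in L^2(D)$ and $g_0\in L^2(\Sigma')$, linear in $f$ and of norm at most $\kappa^C\|f\|$, such that
$$(f,z)=(w,P_-z)+(\mathcal Kg_0,\partial_\nu z)\quad\mbox{for all }z\in\mathcal D.$$
Let $g$ be an extension of $\mathcal Kg_0$ supported in a collar of width $\kappa^{-C}$. By Lemma \ref{approx}(ii), the lower bound for $|\partial_yu_0|$ persists in this collar. Green's formula gives $(w+g,P_-z)=(f+P_+g,z)$ for all $z\in\mathcal D$. Since the Dirichlet Laplacian is self-adjoint, $w+g\in\mathcal D$ and $P_+w=f$. The $H^2$ bound follows from \eqref{H2}. \qed

\subsection{An exact solution in the perturbed wedge}
\begin{prop}\label{exact}
Let $\gamma\geq1$ and $\beta=10(\gamma+1)$. For all large $m$ there is a smooth function $\eta$ with $\|\eta\|_{C^2}\le\kappa^{-1}$, vanishing near the edges, near the bottom face and for $x\ge3r_2$, with the following property. Let $D_m$ be the image of $D$ under $\Psi(x,\theta,y)=(x,\theta,y+\eta)$. Then there is $u\in H^2(D_m)\cap H^1_0(D_m)$, supported in $x\le r_2$, such that
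\begin{equation}\label{quasi}
\|u\|=1,\qquad\|(\Delta+k^2)u\|\le\exp(-k^\gamma).
\end{equation}
\end{prop}
\pf For $f\in L^2(D)$ take $(w,g)$ from Lemma \ref{inv}, and set
$$\eta=\chi(x/r_2)\frac{e^\psi g}{\partial_yu_0},\qquad\tilde u=u_0+e^\psi(w+g).$$
The function $\tilde u$ vanishes on both faces. By Lemma \ref{approx}(ii),
\begin{equation}\label{eta}
|\nabla^j\eta|\le\kappa^Ce^\psi\alpha^{-1}\|f\|\le\kappa^{2C}\|f\|\quad\mbox{on }\operatorname{supp}\eta,\qquad j\le2 .
\end{equation}
Write $A_0=\Delta+k^2$, and let $A_\eta$ be its pull-back by $\Psi$. The part of $A_\eta$ that is linear in $\eta$ is $A'=\eta\partial_yA_0-A_0\eta\partial_y$. For $x\le r_2$ we have $e^\psi g=\eta\partial_yu_0$, and hence
$$A_\eta\tilde u=e^\psi f+A_0u_0+\eta\,\partial_yA_0u_0+Q(f),$$
where
$$Q(f)=(A_\eta-A_0)\big(e^\psi(w+g)\big)+(A_\eta-A_0-A')u_0 .$$
By \eqref{eta}, the last term is bounded pointwise by $\kappa^C(e^\psi/\alpha)^2\alpha\|f\|^2$. Thus $\|e^{-\psi}Q(f)\|\le\kappa^C\|f\|^2$ when $\|f\|\le\kappa^{-C}$. In the same way, $e^{-\psi}Q$ has Lipschitz constant at most $\kappa^{C-n/2}$ on the ball $\|f\|\le\kappa^{-n/2}$.

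The exponents $C$ do not depend on $n$. For large $n$, Lemma \ref{approx}(i) therefore shows that
$$f\mapsto-\mathbf 1_{x\le r_2}\,e^{-\psi}\big(A_0u_0+\eta\,\partial_yA_0u_0+Q(f)\big)$$
is a contraction of this ball. At its fixed point, $\tilde u\circ\Psi^{-1}$ solves the Helmholtz equation exactly for $x<r_2$.

Multiply this solution by $\chi(2x/r_2)$. The product has norm at least $\kappa^{-C}$. Its residual is at most $\kappa^Ce^{-\Phi(r_2/2)}$, and
$$\Phi(r_2/2)\ge c\,r_2P(0)(r_2/r_1)^\beta\ge\kappa^{\beta/10}=\kappa^{\gamma+1}.$$
Normalization gives \eqref{quasi}. \qed

\section{Nodal sets and null controllability}
We now prove Theorem \ref{main}. Proposition \ref{exact} is used with the exponent $\gamma_1=4\gamma+12$.

\subsection{The Lipschitz domain}
Let $\Omega_0=\{0<x_3<1-\rho\}$ be a solid cone, and let $\mathcal C$ be its rim. Take a rapidly increasing sequence $m_j$, and translate $D_{m_j}$ upward by the corresponding length $4r_2$. The translated wedges are disjoint and converge to $\mathcal C$. The end face of each lies inside $\Omega_0$, while its part $x\le3r_2$ lies outside $\overline{\Omega_0}$. Let $\Omega^0$ be the union of $\Omega_0$ and all these wedges.

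\begin{lem}
$\Omega^0$ is a bounded Lipschitz domain.
\end{lem}
\pf The vector field $\mathbf e=\partial_x+\sqrt3\,\partial_\theta+\frac12\tan\delta\,\partial_y$ is constant in cylindrical coordinates, and $\mathbf e\xi=0$. The top face of each wedge is a graph $y=\mathfrak h(x,\theta)$ with $|\nabla\mathfrak h|\le C$ uniformly in $m$. Moreover $\mathbf e\mathfrak h=o(1)$, since $\mathbf e$ acts only on the slow variable and on $\eta$. Hence
$$\mathbf e(y-\mathfrak h)\ge\tfrac14\tan\delta,\qquad\mathbf ex_3=\tfrac12\sin\delta,\qquad\mathbf e(X-x_3)\ge\tfrac12 .$$
These three functions therefore increase in all directions of a fixed open cone around $\mathbf e$. A segment in such a direction can leave a wedge only through the end face, where it is already in $\Omega_0$. So, away from the axis, $\Omega^0$ is locally invariant under this cone of translations in cylindrical coordinates. It is thus locally a Lipschitz epigraph, and this property is preserved by smooth changes of coordinates. Near the axis, $\Omega^0$ coincides with the convex set $\Omega_0$. \qed

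Choose a nonzero smooth function $h\ge0$ supported in the disk of radius $1/2$. For $0\le s\le1$, let $\Omega^s$ be obtained by lowering the base of $\Omega^0$ to $x_3=-sh(x_1,x_2)$. Extended by zero, the functions $u_j$ of Proposition \ref{exact} belong to the domain of the Dirichlet Laplacian of every $\Omega^s$. They satisfy
\begin{equation}\label{qj}
\|u_j\|=1,\qquad\|(\Delta+k_j^2)u_j\|\le e_j:=\exp(-k_j^{\gamma_1}).
\end{equation}

\subsection{Failure of observability}
By Duhamel's formula, $\|e^{t\Delta}u_j-e^{-k_j^2t}u_j\|\le te_j$. If $\overline\omega\cap\mathcal C=\emptyset$, then $u_j=0$ on $\omega$ for large $j$. For $f=u_j$ the integral in \eqref{obs} is at most $T^3e_j^2$, while the left side is at least $(e^{-k_j^2T}-Te_j)^2$. Since $\gamma_1>2$, this proves (iii) for every $\Omega^s$.

\subsection{Localized eigenfunctions}
The ordered eigenvalues $\Lambda_i(s)$ of $\Omega^s$ are nonincreasing and piecewise analytic in $s$ \cite{Kato}. Outside a countable set of $s$, Hadamard's formula gives
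$$-\Lambda_i'(s)=\int h\,|\partial_\nu\varphi|^2\,dx_1dx_2,$$
where $\varphi$ is a corresponding eigenfunction, evaluated on the base.

By \eqref{qj}, the interval $I_j=[k_j^2-e_j,k_j^2+e_j]$ contains an eigenvalue for every $s$. By domain monotonicity, only indices $i\le Ck_j^3$ can occur. For each $i$, the set of $s$ with $\Lambda_i(s)\in I_j$ and $-\Lambda_i'(s)>\sqrt{e_j}$ has measure at most $2\sqrt{e_j}$. Since $\sum k_j^3\sqrt{e_j}<\infty$, almost every $s$ lies in only finitely many of these sets.

Fix such an $s$ and put $\Omega=\Omega^s$. For large $j$ there is an eigenfunction $\varphi_j$ with $\lambda_j\in I_j$ whose normal derivative has norm $O(e_j^{1/4})$ on a fixed smooth patch of the base. The function $F_j=e^{\sqrt{\lambda_j}\,x_4}\varphi_j$ is harmonic in $\Omega\times\R$. H\"older stability for the Cauchy problem \cite{ARRV} gives, on each compact subset of $\Omega$,
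\begin{equation}\label{small}
|\varphi_j|\le Ce^{Ck_j}e_j^{\,c}\le\exp(-k_j^{\gamma_1-1})\quad\mbox{for large }j .
\end{equation}
This proves (ii).

\subsection{The area of the nodal sets}
We use the following theorem of Logunov, Lakshmi Priya and Sartori \cite{LPS}, in dimension four and with exponent $1/2$. Let $F$ be a real harmonic function in $B(z,4R)\subset\R^4$ with $F(z)=0$, and define $N$ by $\sup_{B(z,R)}|F|=2^N\sup_{B(z,R/2)}|F|$. Then
\begin{equation}\label{lps}
\mathcal H^3(\{F=0\}\cap B(z,2R))\ge cR^3N^{1/2}.
\end{equation}

Drop the index $j$, and let $d$ be the distance to $\partial\Omega$. Hardy's inequality gives $\|\varphi/d\|\le Ck$. Hence $|\varphi|\ge c$ at some point with $d\ge c/k$. Since $\Omega$ is Lipschitz, a fixed interior point can be connected to this point by a chain of $O(\log k)$ points $X_i$ with
$$\varrho_i:=d(X_i)/100\ge c/k,\qquad|X_{i+1}-X_i|\le\varrho_i/2 .$$
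The balls $B_i=B((X_i,0),\varrho_i)\subset\R^4$ satisfy $B_{i+1}\subset2B_i$. By \eqref{small}, for some $i$,
$$\sup_{2B_i}|F|\ge\exp(k^{\gamma_1-2})\sup_{B_i}|F| .$$
By Harnack's inequality, $F$ has a zero $z\in3B_i$. Let $R=16\varrho_i$, so that $2B_i\subset B(z,R/2)$ and $B(z,4R)\subset\Omega\times\R$. The three-ball inequality gives, with an absolute $\theta_0\in(0,1)$,
$$\sup_{B(z,R/2)}|F|\le C\big(\sup_{B_i}|F|\big)^{\theta_0}\big(\sup_{B(z,R)}|F|\big)^{1-\theta_0}.$$
The last two inequalities imply $N\ge ck^{\gamma_1-2}$. The zero set of $F$ is $\{\varphi=0\}\times\R$, so \eqref{lps} yields
$$\mathcal H^2(\{\varphi=0\}\cap\Omega)\ge cR^2N^{1/2}\ge ck^{\gamma_1/2-3}=ck^{2\gamma+3}.$$
After finitely many $j$ are discarded, this is (i). The proof of Theorem \ref{main} is complete. \qed

\section{Conclusion}
Neither Yau's upper bound nor the null controllability of the heat equation extends to the Dirichlet Laplacian on all Lipschitz domains in $\R^3$. The example relies on the slant of the slits. Because of it, all diffraction orders in \eqref{ray} decay away from the surface. The direction $\mathbf e$ in which the boundary is a graph then winds around $\mathcal C$, so it cannot be the gradient of a single-valued Carleman weight. The slopes in the construction are large, and some lower bound on them is necessary by \cite{AEWZ,LMNN}. We have not determined the smallest Lipschitz constant for which either estimate fails.

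\appendix
\section{Proof of Lemma \ref{lemW}}
Put $\varepsilon=\kappa^{-1/3}$ and $s=(s_1,s_2)=(x,y)/\ell$. On functions $e^{i\kappa\theta}w(s)$, the operator $\ell^2\cP$ acts as
$$\Delta_s+E-\mathcal V+O(\varepsilon^2),\qquad\mathcal V=2(s_1\cos\delta+s_2\sin\delta),$$
where the remainder has an expansion in $\varepsilon$ with polynomial coefficients. Let $E_0$ and $W_0>0$ be the first Dirichlet eigenvalue and eigenfunction of $-\Delta+\mathcal V$ in the sector $0<s_2<s_1\tan\delta$. The resolvent is compact, and $E_0$ is simple.

\medskip\noindent\emph{The cell problem.} For $|E-E_0|\le1$ the top face is $Y=\hat H(s_1,\xi)$, where $\hat H=\sigma H$. We freeze $\hat H$ smoothly beyond $s_1=\kappa^{1/10}$, so that all its derivatives are bounded. On functions $e^{i\kappa\theta}Z(s_1,\xi,Y)$, the operator $K^{-2}\cP$ has an expansion $\sum\varepsilon^i\cL^{(i)}$ with polynomial coefficients, and
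$$\cL^{(0)}=\partial_\xi^2+\partial_Y^2+\tfrac{3i}2\partial_\xi .$$
A $\pi$-periodic harmonic $e^{in\xi}$ has $\omega^2=n^2+3n/2$, which is at least $1$ for even $n\ne0$.

We claim that for $\pi$-periodic data $f,g$, with $f$ exponentially decaying, there are a unique exponentially decaying $Z$ and a unique constant $c$ such that
\begin{equation}\label{bl}
\cL^{(0)}Z=f\quad\mbox{in }Y>\hat H,\qquad Z+c=g\quad\mbox{on }Y=\hat H .
\end{equation}
The problem for $Z+c$ has index zero, so it suffices to prove uniqueness. For zero data, $w=e^{3i\xi/4}(Z+c)$ solves $\Delta w+\frac9{16}w=0$. The multiplier $\partial_Y\bar w$ equates $\int|\nu_Y||\partial_\nu w|^2$ over one period of the profile with
$$\lim_{Y\to\infty}\int_0^\pi\big(|w_Y|^2-|w_\xi|^2+\tfrac9{16}|w|^2\big)\,d\xi=0 .$$
Hence $w=0$, and the claim follows.

\medskip\noindent\emph{The recursion.} We seek finite sums
$$W=e^{i\kappa\theta}\Big(\sum_{j\ge0}\varepsilon^jW_j(s)+\chi\Big(\frac{3|s_2|}{s_1\tan\delta}\Big)\sum_{j\ge1}\varepsilon^jZ_j(s_1,\xi,Y)\Big),\qquad\hat E=\sum_{j\ge0}\varepsilon^jE_j,$$
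with $\hat E$ in place of $E$ in the operator. On the top face $s_2=\frac32\varepsilon\hat H$. At order $j\ge1$ we solve \eqref{bl} for $Z=Z_j$ and $c=W_j(s_1,0)$, with
$$f=-\sum_{i\ge1}\cL^{(i)}Z_{j-i},\qquad g=-\sum_{i\ge1}\frac{(3\hat H/2)^i}{i!}\,\partial_{s_2}^iW_{j-i}(s_1,0).$$
Both $Z_j$ and $W_j(s_1,0)$ vanish for $s_1\le1$. With these boundary values, and zero on the bottom face, we then solve
$$(-\Delta+\mathcal V-E_0)W_j=E_jW_0+(\mbox{known terms}).$$
The Fredholm condition determines $E_j$, and we take $W_j\perp W_0$. Each $W_j$ is extended smoothly across the top face for $s_1\ge1/2$. The extension satisfies the equation to infinite order on $s_2=0$. By taking enough terms we make both residuals $O(\kappa^{-J'})$, for any given $J'$.

Cut $W$ off at $s_1\asymp\kappa^{1/20}$ and subtract its small trace. By the decay proved below, this is a quasimode of a self-adjoint operator, so $\operatorname{Im}\hat E=O(\kappa^{C-J'})$. The number $\hat E=E_0+O(\varepsilon)$ depends continuously on $E$ through $H$. The intermediate value theorem gives an $E$ with $\Re\hat E=E$. This proves the residual bounds in (i).

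\medskip\noindent\emph{Upper and lower bounds.} In the sector, $\mathcal V\ge2|s|\cos\delta=\frac94c_*^2|s|$, with equality on the top face. For $c<c_*$ the function $\exp(-c|s|^{3/2})$ is therefore a strict supersolution for large $|s|$. By induction, the maximum principle and local elliptic estimates,
$$|\nabla^iW_j|\le C\exp(-c|s|^{3/2})\quad\mbox{for }|s|\ge\tfrac12\mbox{ and every }c<c_* .$$
The $Z_j$ obey the same bounds in $s_1$.

Let $\phi$ be the polar angle measured from the top face. For $c>c_*$ and small $\phi_0$, the function $\exp(-c|s|^{3/2})\sin(\pi\phi/\phi_0)$ is a subsolution in $0<\phi<\phi_0$ for large $|s|$. Together with Hopf's lemma this gives
$$\partial_{s_2}W_0(s_1,0)\ge c'\exp(-cs_1^{3/2})\quad\mbox{for }s_1\ge1\mbox{ and every }c>c_* .$$
For $x\le2C_1r_0$ we have $s_1^{3/2}=O(\log\kappa)$. On the top face, both bounds are therefore $\kappa^{o(1)}\alpha_W$.

At the vertex, the corner expansion \cite{Gri,NP} gives $\nabla^iW_j=O(|s|^{\pi/\delta-i})$. The leading coefficient of $W_0$ there is positive, because $W_0>0$. The rest of (i) follows, and so does (ii).

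Finally, put $a=\ell^{-1}\partial_{s_2}W_0(s_1,0)$ for $s_1\ge1$. Near the top face, the leading part of $W$ is $K^{-1}a\,e^{i\kappa\theta}(Y+Z+c)$, where $(Z,c)$ solves \eqref{bl} with $f=0$ and $g=-\hat H$. By the two bounds above, the later terms and the slow derivatives have relative size $\varepsilon\kappa^{o(1)}$. Also $\hat H=\sigma h+o(1)$, where $h$ is the profile of the mode with $p=0$. Let $F_\sigma$ be the trace of $\partial_Y(Y+Z)$ for the profile $\sigma h$. By Remark \ref{finite} it has no zero of infinite order, and (iii) follows. \qed

\end{document}
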